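\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Connected components of Hilbert schemes of curves]{Universality for connected components of Hilbert schemes of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C05, 14H50, 14N20}
\keywords{Hilbert scheme, locally Cohen--Macaulay curve, connected component, configuration of lines, Murphy's law, Galois action}

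\begin{abstract}
Using rigid configurations of lines, we prove that every variety over $\overline{\QQ}$ is stably birational to a whole connected component of a Hilbert scheme $H_{d,g}$ of locally Cohen--Macaulay curves in $\PP^3$. More generally, up to nilpotents and rational fibers, every quasi-projective scheme over $\overline{\QQ}$ occurs, near any finite set of its points, as an open and closed part of $H_{d,g}$. It follows that the irreducible components of a connected component can meet according to any connected graph, and that the absolute Galois group of $\QQ$ acts faithfully on the connected components of these Hilbert schemes.
\end{abstract}

\maketitle

\section*{Introduction}

Degeneration to Borel ideals is the main source of global information on Hilbert schemes. It underlies the connectedness theorem of R.~Hartshorne \cite{H66} and the bound of A.~Reeves \cite{R} on the number of irreducible components needed to reach the lexicographic one. In \cite{LR,CLMR} it is used, through Gr\"obner strata and segment ideals, to study the rationality of components and their singularities.

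Such degenerations usually create embedded points, so they leave the open subscheme $H_{d,g}$ of locally Cohen--Macaulay curves in $\PP^3$. The extremal curves of \cite{MDP} have been the candidate to replace the lexicographic point, and it was asked in \cite{MDP,H01} whether $H_{d,g}$ is connected. This is true for $d\leq 4$ \cite{N,NS} and for genus close to the maximum (see \cite{H01}). By means of initial ideals, the divisors on a smooth quadric \cite{LS} and all smooth irreducible curves \cite{HLS} have been connected to extremal curves. In the opposite direction, R.~Vakil \cite{V} showed that Hilbert schemes have arbitrary singularities, and asked about curves in $\PP^3$. His theorem is local, and does not describe any connected component as a whole.

In section 1 we collect two consequences of the absence of embedded points in a limit, and we recall Lie's correspondence between lines and spheres (see \cite{Z} for an arithmetic use of it). In section 2 we use this correspondence to construct rigid configurations of lines, by an argument in the spirit of \cite{BQ}. In section 3 we join several of them into a mechanism whose positions are the points of a given scheme. The idea of encoding equations in this way goes back to von Staudt and is the basis of \cite{Mn,KM}.

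In section 4 we double some of the lines, as in \cite{Fe}, and show that the curves so obtained deform only to curves of the same kind. In section 5 we show that all their other limits have embedded points. The reason is a competition between two weighted initial ideals: a point of high multiplicity excludes the weights close to the lexicographic order, and many lines on a quadric exclude the remaining ones.

In section 6 we prove the main result (Theorem \ref{main}): every reduced quasi-projective scheme over $\overline\QQ$ is, near any finite set of points, the base of a fibration with rational fibers whose total space is a union of connected components of $(H_{d,g})_{\rm red}$. The case of two points answers the question of \cite{MDP,H01} in the negative. The general case shows that the connected components have arbitrary stable birational type and arbitrary incidence graph, and that $\mathrm{Gal}(\overline\QQ/\QQ)$ permutes them faithfully. For moduli of surfaces of general type, the last property was proved for irreducible components in \cite{EV} and for connected components in \cite{BCG}.

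\section{General setting}

Let $K=\overline\QQ\subset\mathbb C$. A \emph{curve} is a closed subscheme of $\PP^3$ of pure dimension one without embedded points, and $H_{d,g}$ is the Hilbert scheme of curves of degree $d$ and arithmetic genus $g$. We set $R:=K[[t]]$ and $F:=K((t))$.

A \emph{family of curves} is a closed subscheme $\cC\subset\PP^3_R$, flat over $R$, whose special fiber $C_0$ is a curve. Its local rings at closed points have depth $2$. The \emph{limit} of a subscheme of the generic fiber is the special fiber of its closure. Properness of a morphism of $K$-schemes of finite type, and openness of a closed subset, can be tested on $R$-points, and in doing so we may replace $t$ by a root of it.

\begin{remark}\label{conn}
By \cite{H62}, the punctured spectrum of a noetherian local ring of depth at least $2$ is connected. Suppose that the generic fiber of $\cC$ is supported on lines defined over $F$, and let $z\in C_0$. Call two of these lines \emph{adjacent at $z$} if they have the same limit, or if they meet at a point with limit $z$. Then any two lines whose limits contain $z$ are joined by a chain of such lines, each adjacent at $z$ to the next.
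\end{remark}

Write $\PP^3_R=\mathrm{Proj}\,R[X]$, with $X=(X_0,\ldots,X_3)$. Let $\cO$ be the local ring of $\PP^3_R$ at the closed point $[1:0:0:0]$. For a line $\ell\subset\PP^3_F$, the image $R[X]_\ell$ of $R[X]$ in the coordinate ring of $\ell$ is a polynomial ring over $R$ in two variables. For a form $f$ over $F$ we denote by $v_\ell(f)$ the largest $k$ such that $f|_\ell\in t^kR[X]_\ell$. By Gauss' lemma, $v_\ell$ is a valuation.

\begin{lemma}\label{key}
Let $\cC$ be a family of curves with generic fiber $D\cup\ell$, where $\ell$ is a line and $D$ is a curve not containing $\ell$. Let $f,h\in R[X]$ be forms such that $f$ vanishes on $D$, $v_\ell(f)\leq\kappa$, and $h$ vanishes on the scheme $D\cap\ell$. Then there is $\varphi\in\cO$ which vanishes on $D$ and agrees on $\ell$ with $t^\kappa h/X_0^{\deg h}$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ and $\ell_R\cong\PP^1_R$ be the closures of $D$ and $\ell$. We have $\cI_\cC=\cI_{\mathcal D}\cap\cI_{\ell_R}$, so the ideal $J:=\cI_{\mathcal D}\cO_{\ell_R}$ is isomorphic to the kernel of $\cO_\cC\to\cO_{\mathcal D}$. At closed points $\cO_\cC$ has depth $2$ and $\cO_{\mathcal D}$ has positive depth. Hence $J$ has depth $2$ and is invertible. It is therefore generated by a form $t^{k}f_0$, where $v_\ell(f_0)=0$ and $f_0$ defines $D\cap\ell$. Since $f|_\ell$ is a section of a twist of $J$, we get $k\leq\kappa$. Since $f_0$ divides $h|_\ell$, the form $t^\kappa h|_\ell$ is a section of a twist of $J$, too.
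\end{proof}

We write the points of $\PP^3$ as pairs $(\xi,\eta)\in K^2\oplus K^2$. For $(x,r)\in K^3\times K$ we set
\[
M(x,r):=\begin{pmatrix} r+x_3& x_1-ix_2\\ x_1+ix_2& r-x_3\end{pmatrix},\qquad \ell(x,r):=\{(\xi,M(x,r)\xi)\}.
\]
These are the lines disjoint from $L_\infty:=\{\xi=0\}$. We call $r$ the \emph{level} of $\ell(x,r)$. With $|x|^2:=\sum x_j^2$,
\begin{equation}\label{meet}
\ell(x,r)\cap\ell(x',r')\neq\emptyset\iff |x-x'|^2=(r-r')^2 .
\end{equation}
So we may think of $\ell(x,r)$ as the oriented sphere with center $x$ and radius $r$. Translations and dilations of $(x,r)$, and rotations of $x$, are induced by projectivities of $\PP^3$.

\begin{remark}\label{coord}
(1) Let $L_a:=\ell(0,a)$. For $c=[\xi]\in\PP^1$ let $(a;c)$ be the point $(\xi,a\xi)\in L_a$. The group $G:=\PGL_2$ acts diagonally on $(\xi,\eta)$. It is the group of projectivities preserving each of $L_0,L_1,L_2$. It preserves levels, and $\gamma(a;c)=(a;\gamma c)$.

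(2) A line $\ell\neq L_a$ through $(a;c)$ has a \emph{direction} $y\in\PP^1$, namely its image under the $G$-equivariant projection $(\xi,\eta)\mapsto\eta-a\xi$. Two such lines, with data $(c,y)$ and $(c',y')$, meet if and only if $c=c'$ or $y=y'$.

(3) A \emph{null point} is a point defined over $\QQ(i)$ at which the split Hermitian form $\mathrm{Im}(\bar\xi^{\,T}\eta)$ vanishes. Null points are Zariski dense in $\PP^3$. For $z\in\QQ(i)^4$, the orthogonal of $\ell(z)$ is $\ell(\bar z)$, and $\ell(z)$ is isotropic exactly when $z\in\QQ^4$.
\end{remark}

\section{Rigid configurations of lines}

\begin{definition}
(1) Let $H_1,\ldots,H_s$ be planes through a point $p$, no three of which contain a common line. The union of the lines $H_a\cap H_b$ is a \emph{star} of order $s$ with vertex $p$.

(2) A \emph{configuration} $W$ is a finite set of lines, each colored red or blue, with the following properties. The red lines are pairwise disjoint, the union $B$ of the blue lines is a disjoint union of lines and stars, and no red line contains a vertex. A point where a red and a blue line meet is a \emph{node}. We also write $W$ for the reduced union of the lines.

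(3) A \emph{motion} of $W$ is a first order deformation of each red line and of the scheme $B$ which preserves every node. This means that at a node $z\in L\cap B$ the two normal vectors agree in $T_z\PP^3/(T_zL+T_zB)$. We say that $W$ is \emph{rigid} if the Lie algebra of $\PGL_4$ maps bijectively onto the space of motions.

(4) A line or a star is \emph{pinned} by some lines of the other color if it has no nonzero first order deformation preserving its nodes with these lines, when the latter are kept fixed.
\end{definition}

\begin{remark}\label{rigid}
(1) Adding pinned lines or stars to a rigid configuration gives a rigid configuration. By \eqref{meet}, $\ell(z)$ is pinned by lines $\ell(z_k)$ meeting it when the vectors $z-z_k$ span $K^4$. For instance, a sphere of nonzero radius is pinned by four non-coplanar points on it.

(2) The motions of $W$ form the tangent space of the scheme which parameterizes the red lines, the subscheme $B$, and one point of $L\cap B$ for each node. If $W$ is rigid, the orbit map from $\PGL_4$ to this scheme is \'etale. Hence every deformation over $R$ of these data is induced by an element of $\PGL_4(R)$.
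\end{remark}

Let $\mathcal A:=\{3,5,6,11,13,14,19,21,29\}$. A \emph{lattice line} is a red line $\ell(x,0)$ or a blue line $\ell(x,\sqrt A/2)$, with $x\in\QQ^3$ and $A\in\mathcal A$. The elements of $\mathcal A$ are squarefree, so by \eqref{meet} distinct lattice lines of the same color are disjoint. For a finite set $P\subset\QQ^3$, let $\Gamma(P)$ consist of the lines $\ell(x,0)$ with $x\in P$, and of the blue lattice lines whose sphere contains four non-coplanar points of $P$. A \emph{box} is a set $[-n,n]^3\cap\ZZ^3$ with $n\geq5$.

\begin{remark}\label{grid}
An element of the Lie algebra of $\PGL_4$ gives a vector field of degree at most $2$ in the coordinates $(x,r)$. If it vanishes at $\ell(x,0)$ for all $x$ in a $3\times3\times3$ grid, it vanishes on the whole linear complex $r=0$. Then it fixes every point of $\PP^3$, and so it is zero.
\end{remark}

\begin{proposition}\label{box}
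For every box $P$, the configuration $\Gamma(P)$ is rigid.
\end{proposition}

\begin{proof}
The blue lines are pinned by the red ones. By Remark \ref{grid}, it suffices to show that the motions of the red lines form a space of dimension at most $15$. Let $(a(x),a_4(x))\in K^3\times K$ be the velocity of $\ell(x,0)$, with $a=(a_1,a_2,a_3)$. Differentiating \eqref{meet}, we see that for each blue line $\ell(c,r)$ the function $(x-c)\cdot a(x)+ra_4(x)$ agrees with an affine function of $x$ on the points of $P$ on that sphere. Its alternating sum over the vertices of an inscribed rectangle is therefore zero.

For distinct $j,k,l\in\{1,2,3\}$, consider the rectangles in $P$ with sides $(u,v)$ or $(2u,v)$, where $(u,v)=(e_j,e_k)$ or $(e_j+e_k,e_j-e_k)$. Their squared diagonals are $2,5,4,10$. Adding $n^2$, for $n$ in $\{1,2,3\}$, $\{1,3,4\}$, $\{1,3,5\}$, $\{1,2,3\}$ respectively, gives elements of $\mathcal A$. So each rectangle lies on three blue spheres, circumscribed to the cuboids of these heights $n$ erected on it inside $P$. The three pairs $(n,r)$ lie on a hyperbola, hence are not collinear, and we get three independent relations. If $T_u$ is the shift by $u$ and $\Delta_u:=T_u-1$, for a rectangle with sides $(u,v)$ they read
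\begin{gather}
\Delta_u\Delta_v a_l=\Delta_u\Delta_va_4=0,\label{r1}\\
(T_u+1)\Delta_v(u\cdot a)+(T_v+1)\Delta_u(v\cdot a)=0.\label{r2}
\end{gather}
Subtracting $(T_u+1)$ times \eqref{r2} from the same relation for $(2u,v)$, we obtain
\begin{equation}\label{r3}
\Delta_u^2\Delta_v(u\cdot a)=0 .
\end{equation}
For the diagonal square centered at $x$, relation \eqref{r2} is
\begin{equation}\label{r4}
a_j(x+e_j)-a_j(x-e_j)=a_k(x+e_k)-a_k(x-e_k).
\end{equation}

By \eqref{r1}, the functions $a_l$ and $a_4$ have zero mixed difference, and equal second differences, in the directions $e_j,e_k$. Thus $a_4$ is a combination of $|x|^2,x_1,x_2,x_3,1$, and
\[
a_1=\alpha_1(x_1)(x_2^2+x_3^2)+\beta_{12}(x_1)x_2+\beta_{13}(x_1)x_3+\delta_1(x_1),
\]
with similar expressions for $a_2,a_3$. By \eqref{r3}, the $\alpha_j$ and $\beta_{jk}$ are affine functions. The slopes of $\alpha_j$ and $\alpha_k$ are equal by \eqref{r4}, and opposite by \eqref{r2} (look at the coefficient of $x_jx_k$). So the $\alpha_j$ are constant.

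Now \eqref{r4} shows that $\delta_j(x_j+1)-\delta_j(x_j-1)$ is affine. Hence $\delta_j$ is the sum of a quadratic polynomial and a term $\epsilon_j(-1)^{x_j}$. Relation \eqref{r3} with $u=e_j+e_k$ gives $\epsilon_j=0$. So $a$ is a polynomial vector field of degree at most $2$. For such a field, \eqref{r2} and \eqref{r4} say that $\partial_ja_k+\partial_ka_j=0$ and $\partial_ja_j=\partial_ka_k$. These are the equations of the conformal vector fields of $3$-space, which form a space of dimension $10$. The total dimension is at most $10+5$.
\end{proof}

\begin{proposition}\label{quadrics}
There are an integer $q$ and a set $\mathcal Q$ of at most $q$ smooth quadrics, each with a chosen ruling, with the following property. For every large box $P$ and every $N\geq1$ there is a rigid configuration $\Gamma(P,N)\supseteq\Gamma(P)$ of lattice lines such that:
\begin{itemize}
\item[(i)] every line of $\Gamma(P,N)\setminus\Gamma(P)$ belongs to a chosen ruling; each chosen ruling contains a line of $\Gamma(P)$, and its lines disjoint from $L_\infty$ have the same level;
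\item[(ii)] for every line $\lambda$ and point $o\in\lambda$, some $Q\in\mathcal Q$ is transversal to $\lambda$, does not contain $o$, and has at least $N$ blue lines of $\Gamma(P,N)$ in its chosen ruling;
\item[(iii)] $\Gamma(P,N+1)$ is obtained from $\Gamma(P,N)$ by adding at most $q$ lines.
\end{itemize}
\end{proposition}

\begin{proof}
The lines $\ell(x,r)$ with $r$ fixed and $x$ on a real circle belong to a ruling of a smooth quadric. Different pairs (circle, level) give different quadrics, because the real points equidistant from all points of a circle lie on its axis.

Consider the pairs $(c,\rho)$, where $c\in(\ZZ+\frac12)^3$ and $\rho$ is a rational rotation of infinite order whose axis meets $\ZZ^3$ and misses $c$. Every rational direction occurs for the axis. The lines $\ell(\rho^jc,\sqrt3/2)$ lie in a ruling, and the rulings so obtained are Zariski dense among those contained in the linear complex $r=\sqrt3/2$.

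This complex is the set of isotropic lines of a symplectic form. The symplectic group has two orbits on the flags $o\in\lambda$, according to whether $\lambda$ is isotropic. The tangent lines of a smooth quadric form an irreducible quadratic complex, so each orbit contains flags with $\lambda$ transversal to the quadric and $o$ outside it. Hence every flag is in this position with respect to the quadric of some pair $(c,\rho)$. The condition is open on the flag, so finitely many pairs suffice.

Choose a box $P_1$ such that, for each of these pairs, $\ell(c,\sqrt3/2)\in\Gamma(P_1)$ and $P_1\cap\rho P_1$ contains a $3\times3\times3$ grid. For $P\supseteq P_1$ let $\Gamma(P,N)$ be the union of $\Gamma(P)$ and of all $\rho^j\Gamma(P_1)$ with $0\leq j\leq N$. It is rigid by Proposition \ref{box} and Remark \ref{grid}. Each line of $\Gamma(P_1)$ is either fixed by $\rho$ or moves in a ruling. Let $\mathcal Q$ be the set of the corresponding quadrics, and let $q$ be the number of pairs times the number of lines of $\Gamma(P_1)$.
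\end{proof}

We call a line $\ell(z)$, with $z\in\QQ(i)^4$, \emph{admissible} if it contains a null point and the Hermitian form is nondegenerate on it. A general line over $\QQ(i)$ through a null point is admissible.

\begin{lemma}\label{pins}
Let $\ell(z)$ be admissible. Null points are dense on it, and the lines $\ell(y)$ with $y\in\QQ^4$ which meet it are dense in the surface of the lines meeting $\ell(z)$ and $\ell(\bar z)$. The level is not constant on this surface.
\end{lemma}

\begin{proof}
The Hermitian form is hyperbolic on $\ell(z)$, hence on its orthogonal $\ell(\bar z)$ by Witt's theorem. So null points are dense on both lines, and the join of two of them is isotropic. Write $z=u+iw$ with $u,w\in\QQ^4$. By \eqref{meet}, the surface spans an affine hyperplane orthogonal to $w$. The restriction of the Hermitian form to $\ell(z)$ has the indefinite matrix $M(w)$, so $w$ is not parallel to the $r$-axis.
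\end{proof}

\section{Mechanisms}

In this section $X\subset\mathbb A^n$ is a reduced closed subscheme defined over $\QQ$, and $\Sigma\subset X(K)$ is a nonempty finite set. For $\gamma=(\gamma_1,\ldots,\gamma_m)\in G^m$ we put $\gamma_0:=1$.

\begin{proposition}\label{equations}
There is a finite system of equations of the form
\begin{equation}\label{E}
\gamma_v(c)=\gamma_w(c'),\qquad 0\leq v\neq w\leq m,\quad c,c'\in\PP^1(\QQ),
\end{equation}
whose reduced scheme of solutions in $G^m$ is isomorphic, over $\QQ$, to an open subset of $X$ containing $\Sigma$.
\end{proposition}

\begin{proof}
Start from the coordinates and the constants in $\PP^1(\QQ)$, and allow the following step. Take three functions already constructed whose values are distinct at each point of $\Sigma$. Let $\gamma$ be the projectivity sending $0,1,\infty$ to them, and construct $\gamma(\lambda)$, for some $\lambda\in\QQ$.

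From functions $f,f'$ that are finite on $\Sigma$ we get $(1-\lambda)f+\lambda f'$, provided $f\neq f'$ at each point of $\Sigma$. Composing two reflections with general centers, we get every translate $f+a$ with $a\in\QQ$. Using translates to remove the proviso, we get all rational linear combinations. We also get $1/f$, the harmonic conjugate of $f$ with respect to $\pm1$, if $f$ avoids $0,\pm1$ on $\Sigma$. For general $a\in\QQ$ the identity
\[
\frac1{f-a}-\frac1{f-a+1}=\frac1{(f-a)^2+(f-a)}
\]
then gives $f^2$, and so we get products. Thus the equations of $X$ are constructed in finitely many steps.

For each coordinate $x_j$ introduce an unknown $\gamma_v$ with $\gamma_v(\infty)=\infty$ and $\gamma_v(1)=b$, where $b\in\QQ\setminus x_j(\Sigma)$, and represent $x_j$ by $\gamma_v(0)$. For each step introduce an unknown whose values at $0,1,\infty$ are required to be the three given functions. Finally, require the equations of $X$ to be equal to $\gamma_0(0)$. All these conditions have the form \eqref{E}. The unknowns are regular functions of the $x_j$ on the open set where all the triples consist of distinct points, and there are no solutions elsewhere.
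\end{proof}

We regard $\Sigma$ as a subset of $G^m$. We now construct rigid configurations $W_0,\ldots,W_m$, called \emph{bodies}, to be moved by $\gamma_0,\ldots,\gamma_m$. The red lines $L_0,L_1,L_2$, called \emph{hinges}, belong to all the bodies, and the red line $L_3$ belongs to $W_0$.

Except in Step 5, the other lines are defined over $\QQ(i)$. They are chosen one at a time (one star at a time, for stars), disjoint from $L_\infty$ and according to the following rules, in which the lines of Step 5 are disregarded.
\begin{itemize}
\item[(a)] A line put in $W_v$ is disjoint, except where we prescribe otherwise, from the lines already in $W_v$, from the lines $\gamma_v^{-1}\gamma_w\ell$ with $\gamma\in\Sigma$ and $\ell\in W_w$, and from the lines that have been \emph{reserved}.
\item[(b)] Its level is \emph{new}: it differs from the levels of all lines previously chosen or reserved, and from their complex conjugates.
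\end{itemize}
In Steps 1--3 each line is a general admissible line through a null point which lies on none of the lines to be avoided, so the rules can be respected.

\smallskip
\noindent\emph{Step 1.} In each body, pin each hinge by four blue lines through general null points of it. Do the same for $L_3$ in $W_0$.

\smallskip
\noindent\emph{Step 2 (joints).} For each equation \eqref{E} choose a general $a\in\QQ$. Put in $W_v$ a red line through $(a;c)$, and in $W_w$ a blue line through $(a;c')$. They are prescribed to meet when moved by $\gamma_v$ and $\gamma_w$. Choose their directions $y,y'$ so that $\gamma_v(y)\neq\gamma_w(y')$ on $\Sigma$. Then reserve $L_a$.

\smallskip
\noindent\emph{Step 3 (stops).} Form the list of inequalities
\begin{equation}\label{I}
\gamma_v(c)\neq\gamma_w(c')
\end{equation}
consisting of those just imposed on the directions, and of those expressing that nodes of different bodies on a hinge are distinct. They all hold on $\Sigma$. For each of them choose a general $a\in\QQ$, put blue lines through $(a;c)$ and $(a;c')$ in $W_v$ and $W_w$ respectively, and reserve $L_a$.

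\smallskip
We perform Steps 4 and 5 for $W_1$, then for $W_2,\ldots,W_m$, and last for $W_0$. When we come to $W_0$, the number $\mu$ of lines outside $W_0$ is known, and we set
\begin{equation}\label{s}
s:=4\mu+8q+12 .
\end{equation}

\noindent\emph{Step 4.} If $v=0$, add four blue stars of order $s$, made of admissible lines, whose vertices are general null points; in particular the vertices are not coplanar. For every $v$, pin each red line of Step 2 by four admissible blue lines through general null points of it.

Next, pin all the blue lines and stars of $W_v$ by red lines $\ell(y)$ with $y\in\QQ^4$, which we call \emph{pins}. To see that this is possible, take a nonzero section of the normal sheaf of the blue curve. It is nonzero at a general point of some line $\ell(z)$. The lines joining this point to $\ell(\bar z)$ give all the normal directions there. So, by Lemma \ref{pins}, a general pin meeting $\ell(z)$ imposes a condition which the section does not satisfy, and finitely many pins suffice. Rule (a) can be respected because the only lines meeting all these pins are $\ell(z)$ and $\ell(\bar z)$. The latter is not among the lines to be avoided, by rule (b) and because it is disjoint from $\ell(z)$.

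Finally, choose $\tau_v\in\QQ$ such that $\tau_v$ is new, and $2\tau_v-r$ is new for every level $r$ of a pin. Pin each pin $\ell(c,r)$ by four blue lines $\ell(x,\tau_v)$, where $x$ is a general rational point of the sphere $|x-c|=|r-\tau_v|$. The only lines meeting all such lines are $\ell(c,r)$ and $\ell(c,2\tau_v-r)$, so rule (a) can be respected. If $v=0$, also choose $2q$ \emph{spare} blue lines $\ell(x,\tau_0)$, with $x\in\QQ^3$ general. As the only exception to rule (b), the lines of this paragraph all have the same level $\tau_v$.

\smallskip
\noindent\emph{Step 5.} Let $K_1$ be a number field containing $i$ and all $\sqrt A$ for $A\in\mathcal A$, over which the points of $\Sigma$ are defined. Fix distinct primes $p_0,\ldots,p_m\equiv1\pmod 4$, unramified in $K_1$. Let $n_v$ be a common denominator of the centers of the lines of level $\tau_v$. Add to $W_v$ the image of $\Gamma(P)$, or of $\Gamma(P,N)$ if $v=0$, under the projectivity
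\[
(x,r)\longmapsto\bigl(x/n_v,\ \tau_v+(r-\sqrt{p_v})/n_v\bigr).
\]
Under this map the lines of level $\tau_v$ correspond to spheres with integral center and radius $\sqrt{p_v}$. Each of them contains four non-coplanar points of $\ZZ^3$. We take the box $P$ large enough to contain these points, independently of $N$. From now on $\mathcal Q$ and $\Gamma(P,N)$ denote their images in $W_0$. Any subset of the spare lines may be omitted from $W_0$.

\begin{proposition}\label{mechanism}
For every $N$, the following hold.
\begin{itemize}
\item[(i)] Each $W_v$ is a rigid configuration, and only the identity of $\PGL_4$ preserves each of its red lines.
\item[(ii)] Apart from the hinges, lines of different bodies have different levels.
\item[(iii)] Let $U$ be the reduced scheme of the solutions $\gamma$ of \eqref{E} for which, in $W(\gamma):=\bigcup_v\gamma_vW_v$, two lines meet only if they lie in a common body or form a joint. Then $U$ is an open subset of $X$ containing $\Sigma$. For $\gamma\in U$, the set $W(\gamma)$ is a configuration and the inequalities \eqref{I} hold.
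\end{itemize}
\end{proposition}

\begin{proof}
Consider a line of Step 5 in $W_v$, coming from $\ell(x,r)$, and a line $\ell(z,z_0)$ with $z\in K_1^3$ and $z_0\in\QQ(i)$. Since $\sqrt{p_v}\notin K_1$, by \eqref{meet} they can meet only if $z_0=\tau_v+r/n_v$. This forces $r=0$ and $z_0=\tau_v$. Lines of Step 5 in different bodies $W_v,W_w$ have different levels. They are disjoint in the positions given by $\Sigma$, because the square of the difference of their levels involves $\sqrt{p_vp_w}$ and is not in $K_1$. So the lines of Step 5 meet no reserved line and, on $\Sigma$, no line of another body. Within $W_v$ they create only nodes, among themselves and with the lines of level $\tau_v$.

Together with rules (a) and (b), this proves (ii) and (iii). Note that if an inequality \eqref{I} failed, the two lines of the corresponding stop would meet.

The lines of Step 5 form a rigid configuration. They pin the lines of level $\tau_v$, these pin the pins, the pins pin the other blue lines and the stars, and these pin the remaining red lines. So $W_v$ is rigid. The Pl\"ucker vectors of its red lines are pairwise non-orthogonal. They span $\bigwedge^2K^4$, because those of Step 5 span the hyperplane of one level and the hinges have other levels. If a matrix preserves each red line, the product of any two of its eigenvalues on these vectors is its determinant. So it acts as a scalar on $\bigwedge^2K^4$, and it is trivial in $\PGL_4$.
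\end{proof}

\section{Double structures and their deformations}

Let $W=W(\gamma)$ with $\gamma\in U$, and let $M_1,\ldots,M_k$ be its red lines. The image $F_j$ of $\cI_W$ in the conormal bundle $\cO_{M_j}(-1)^2$ is a vector bundle of rank two. Indeed, at a node we have $\cI_{M_j}=(x,y)$ and $\cI_W=(x,yz)$, so $F_j$ is freely generated by $x$ and $zy$. For $e_j\geq0$ the bundle $F_j^\vee(e_j)$ is globally generated and has no $H^1$.

A choice of surjections $\phi_j:F_j\to\cO_{M_j}(e_j)$ defines a curve $C\supset W$ with
\begin{equation}\label{double}
0\to\bigoplus_j\cO_{M_j}(e_j)\to\cO_C\to\cO_W\to0 .
\end{equation}
Its degree and genus are given by
\begin{equation}\label{dg}
d=\deg W+k,\qquad 1-g=\chi(\cO_W)+\sum_j(e_j+1).
\end{equation}

The curves $W(\gamma)$ form a flat family over $U$, and the $F_j$ form vector bundles. So the data $(\gamma,[\phi_1],\ldots,[\phi_k])$ form an open subset $Z'$ of a fiber product of projective bundles over $U$, and $Z'\to U$ is surjective. We set $Z:=\PGL_4\times Z'$ and define
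\[
\Psi:Z\longrightarrow H_{d,g},\qquad(\theta,\gamma,\phi)\longmapsto\theta C .
\]
\emph{From now on, the $e_j$ are distinct, nonnegative, and larger than $d-\chi(\cO_{W'})$ for every union $W'$ of lines of $W$.}

\begin{lemma}\label{injective}
The morphism $\Psi$ is injective on $K$-points and on tangent spaces.
\end{lemma}

\begin{proof}
The curve $\theta C$ determines its support and, by \eqref{double}, the integer $e_j$ attached to each red line. So it determines each line $\theta M_j$. By Proposition \ref{mechanism}(i) it determines $\theta$ and all $\theta\gamma_v$, and then it determines $[\phi_j]$. The same argument applies to first order deformations. Indeed, in characteristic zero a nonzero first order displacement of the line $x=y=0$ changes the ideal $(x^2,y)$, and stabilizers are reduced.
\end{proof}

\begin{lemma}\label{recognize}
Let $\cC$ be a family of curves containing $\theta W(\gamma)$, with $\theta\in\PGL_4(R)$ and $\gamma\in U(R)$. Suppose that one of its two fibers is obtained from the corresponding fiber of $\theta W(\gamma)$ as in \eqref{double}. Then $\cC$ comes from an $R$-point of $Z$ lying over $(\theta,\gamma)$.
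\end{lemma}

\begin{proof}
The kernel $\mathcal K$ of $\cO_\cC\to\cO_{\theta W(\gamma)}$ is flat over $R$, and its fibers are subsheaves of the structure sheaves of curves. It is supported on the red lines, with multiplicity one on each. So its generic fiber is a sum of line bundles on these lines. By flatness $\mathcal K$ is a module over their union. Its special fiber is torsion free, so $\mathcal K$ is a sum of line bundles, whose degrees are the $e_j$. The surjection $\cI_{\theta W(\gamma)}\to\mathcal K$ factors through the $F_j$, since it does so at the generic points.
\end{proof}

\begin{proposition}\label{open}
If the special fiber of a family of curves $\cC$ is in the image of $\Psi$, then, after replacing $t$ by a root of it, $\cC$ comes from an $R$-point of $Z$.
\end{proposition}

\begin{proof}
We may assume that the components of the generic fiber are geometrically irreducible, and that $C_0$ is the curve \eqref{double}. Let $C'$ be the union of the components along which the generic fiber is reduced. Then $\chi(\cO_{C'})\leq d$.

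Suppose that $M_j$ is not in the limit of any other component. Then the limit $C'_0$ of $C'$ agrees with $C_0$ at the generic point of $M_j$. The image of $\bigoplus_l\cO_{M_l}(e_l)$ in $\cO_{C'_0}$ contains $\cO_{M_j}(e_j)$ as a summand, and its other summands have nonnegative Euler characteristic. The quotient by this image is the structure sheaf of a subscheme of $W$. If $W'$ is the union of the lines in that subscheme, we get $\chi(\cO_{C'_0})\geq e_j+1+\chi(\cO_{W'})>d$, a contradiction.

So each $M_j$ is in the limit of a nonreduced component. The limit cycle of the support of such a component is connected. It is at most $\sum M_l$, because $C_0$ is double along the red lines and reduced along the blue ones. As the red lines are disjoint, this cycle is a single line. Therefore the generic fiber consists of double structures on lines with limits $M_1,\ldots,M_k$, and of the reduced curve $C'$, whose limit cycle is the blue curve $B$.

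Let $\mathcal M_j$ and $\mathcal B$ be the closures of these lines and of $C'$. The special fiber of $\mathcal B$ is contained in $C_0$, so it equals $B$ outside the nodes. It also does at a node $z$, by the argument of Hironaka's lemma. Namely, if $u$ is a coordinate on the blue line at $z$, the completed local ring of $\mathcal B$ is finite and torsion free of rank one over $R[[u]]$, hence equal to it. By the connectedness theorem quoted in Remark \ref{conn}, $\mathcal M_j\cap\mathcal B$ has positive dimension at $z$. Its special fiber there is a reduced point, so it is a section over $R$. Thus all the nodes persist.

By Remark \ref{rigid}(2), the deformation of each body is of the form $\theta_vW_v$, with $\theta_v\in\PGL_4(R)$ reducing to $\gamma_v$. The elements $\tilde\gamma_v:=\theta_0^{-1}\theta_v$ preserve the hinges, so they lie in $G(R)$. The two lines of each joint still meet, and their directions are distinct by \eqref{I}. By Remark \ref{coord}(2), $\tilde\gamma$ satisfies \eqref{E}. So $\tilde\gamma\in U(R)$, and Lemma \ref{recognize} applies.
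\end{proof}

\section{Limits of double structures}

In this section $\cC\subset\mathrm{Proj}\,R[X]$ is a family of curves whose generic fiber is $\Psi(\theta,\gamma,\phi)$, for an $F$-point of $Z$. We use $\theta$ to identify this fiber with a curve $C\supset W(\gamma)$ in the standard space $\PP^3_F$, in which $W_0$ is defined over $K$.

By the theory of elementary divisors, we may assume that
\[
X_j=t^{w_j}x_j,\qquad 0=w_0\leq w_1\leq w_2\leq w_3,
\]
where $x_0,\ldots,x_3$ is a basis of the standard linear forms with coefficients in $R$. We may still multiply $x_j$ by a unit, or add to it an $R$-multiple of $x_l$ with $l<j$. We have $\theta\in\PGL_4(R)$ exactly when $w_3=0$.

We speak of \emph{reduction} modulo $t$ with respect to the coordinates $x_j$, and of \emph{limit} with respect to the coordinates $X_j$. Let $\lambda$ be the reduction of the line $x_0=x_1=0$, and $o$ the reduction of the point $x_0=x_1=x_2=0$. Let $n_0$ be the number of lines of $W(\gamma)$ outside $\Gamma(P,N)\setminus\Gamma(P)$, counting all the spare lines. It does not depend on $N$.

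\begin{remark}\label{red}
(1) The reduction of a line of $W(\gamma)$ outside $W_0$ is not a line of $W_0$. Indeed, it either meets $L_\infty$ or keeps its level.

(2) If the reduction of a form $f\in R[x]$ does not vanish on a line $\ell\in W_0$, then $v_\ell(f)\leq0$, because $R[X]\subseteq R[x]$.

(3) Since $C$ has no embedded points, a form vanishes on a union of its primary components as soon as it does so at their generic points. At the generic point of any line of $W(\gamma)$, the square of an equation of that line vanishes on $C$.
\end{remark}

\begin{lemma}\label{first}
We have $w_3\leq4n_0w_2$.
\end{lemma}

\begin{proof}
The vertex $p$ of one of the four stars is not on the reduction of the plane $x_0=0$. Thus $p\neq o$, and we may assume that $x_1,x_2,x_3$ vanish at $p$. Let $h_1,\ldots,h_s$ be equations over $K$ of the planes $H_1,\ldots,H_s$ of this star. At most two of these planes contain $o$, and we may assume that $H_1,H_2$ do not. Let $\ell:=H_1\cap H_2$, write $C=D\cup\ell$, and let $\Pi$ be the plane spanned by $o$ and $\ell$.

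We construct a form vanishing on $D$ as a product of factors in $R[x]$ whose reductions do not vanish on $\ell$.

First we take the squares of the quadrics of $\mathcal Q$. None of them contains $\ell$. Indeed, $\ell$ is not in a chosen ruling because of its level, and it is not in an opposite ruling because it meets no line of $\Gamma(P)$.

For each of the at most $n_0$ remaining lines of $D$ whose reduction is not in $\Pi$, we take the square of a linear form in $x_0,x_1,x_2$ which vanishes on it and has nonzero reduction. That reduction does not vanish on $\ell$, for otherwise it would define $\Pi$.

The lines of $D$ whose reduction is in $\Pi$ are the following. There are at most $\mu$ lines outside $W_0$ and at most one red line of $W_0$. The blue lines of $W_0$ in $\Pi$ meet $\ell$, so they belong to the star. There are at most $(s-2)/2$ of them besides $\ell$, because each $H_a$ meets $\Pi$ in a single line. For each of these lines we take a linear form vanishing on it, with reduction not vanishing on $\ell$, and we square it unless the line is in the star.

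The product $f$ of all these factors satisfies $t^\kappa f\in R[X]$ and $v_\ell(t^\kappa f)\leq\kappa$, where
\[
\kappa:=(4q+2\mu+1+s/2)\,w_3+2n_0w_2 .
\]

Since $o\notin\ell$, the ring of $\ell$ over $R$ has coordinates $x_0,z$, where $z$ is $x_1$ or $x_2$. The scheme $D\cap\ell$ consists of a subscheme at $p$, on which $h_3\cdots h_s$ vanishes, and of a subscheme of length at most $2$ at each node with a pin. So it is contained in the zero scheme of a form $h\in R[x_0,z]$ of degree $\delta\leq2n_0$, which equals on $\ell$ the product of $h_3\cdots h_s$ and of factors $x_0-cz$ with $c\in R$. We have $t^{\delta w_2}h\in R[X]$.

Set $X_0=x_0=1$. By Lemma \ref{key} there is $\varphi\in\cO\subset R[[X_1,X_2,X_3]]$ which vanishes on the other lines of the star and equals $t^{\kappa+\delta w_2}h$ on $\ell$. Its homogeneous component of degree $s-2$ agrees on the whole star with $t^{\kappa+\delta w_2}h_3\cdots h_s$. A form of degree $s-2$ vanishing on the star vanishes on $s-1$ lines in each $H_a$, so it is divisible by all $h_a$ and is zero. Therefore
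\[
t^{\kappa+\delta w_2}h_3\cdots h_s\in R[X].
\]
Each $h_a$ has a unit among its coefficients in the $x_j$, and the coefficient of $x_3$ is a unit when $o\notin H_a$. By Gauss' lemma, $\kappa+\delta w_2\geq(s-4)w_3$. By \eqref{s}, this gives $w_3\leq(2n_0+\delta)w_2\leq 4n_0w_2$.
\end{proof}

\begin{lemma}\label{second}
There is $N_0$, depending only on $q$ and $n_0$, such that $w_3=0$ if $N\geq N_0$.
\end{lemma}

\begin{proof}
Suppose $w_3>0$, so that $w_2>0$ by Lemma \ref{first}. Take $Q\in\mathcal Q$ as in Proposition \ref{quadrics}(ii). The line $x_0=x_1=0$ meets $Q$ in two $R$-points, whose reductions do not lie on a common line of $Q$. So we can choose coordinates $(u_0:u_1),(v_0:v_1)$ on $Q\cong\PP^1\times\PP^1$ over $R$ such that $x_0,x_1$ span the same module as $u_0v_0,u_1v_1$, and the chosen ruling is $u_1/u_0=\text{const}$. After exchanging the indices if necessary, we may assume that
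\[
x_0=u_0v_0+\beta u_1v_1,\qquad x_1=u_1v_1,\qquad\beta\in R.
\]

The lines of $W(\gamma)$ in the chosen ruling are blue lines of $W_0$, because of their level. Discarding at most three of them, we are left with $2m+1\geq N-3$ lines
\[
\ell_j:\ u_1=c_ju_0\qquad(0\leq j\leq 2m),
\]
where the $c_j$ are units with distinct reductions. Each of the other quadrics of $\mathcal Q$ contains at most two of them. So, if $N-3>2q$, we may assume that $\ell:=\ell_0$ lies on none of these quadrics. Write $C=D\cup\ell$.

Multiplying squares of these quadrics by suitable linear forms, we obtain a form $S\in R[x]$ of degree at most $\sigma:=4q+2n_0+3$ with two properties. It vanishes on all the primary components of $C$ other than $\ell_0,\ldots,\ell_{2m}$, and its reduction does not vanish on $\ell$.

On $Q$ consider
\[
\Phi:=v_0^mv_1^m\prod_{j=1}^{2m}(u_1-c_ju_0).
\]
Each of its terms is divisible by $(u_0v_0)^m$ or by $(u_1v_1)^m$. Hence $\Phi$ is the restriction of a form of degree $2m$ in $R[x]$ which has degree at most $m$ in $x_2,x_3$. Since $o\notin Q$, the coefficient of $x_3^2$ in the equation of $Q$ is a unit. Dividing by this equation, we may also assume that $\Phi$ has degree at most $1$ in $x_3$. So the form
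\[
f:=t^{\,mw_1+(m-1)w_2+(\sigma+1)w_3}\,\Phi S
\]
lies in $R[X]$, and it vanishes on $D$.

On $\ell$, the form $\Phi$ is a unit times $(u_0v_0)^mx_1^m$. As $x_0,x_1$ are coordinates on $\ell$ over $R$, we have $R[X]_\ell=R[X_0,X_1]$, so $v_\ell(x_1)=-w_1$. By Remark \ref{red}(2),
\[
v_\ell(f)\leq\kappa:=(m-1)w_2+(\sigma+1)w_3 .
\]
The form $t^{\sigma w_3}S$ lies in $R[X]$ and vanishes on $D\cap\ell$. By Lemma \ref{key}, there is $\varphi\in\cO$ which vanishes on $\ell_1,\ldots,\ell_{2m}$ and equals $t^{\kappa+\sigma w_3}S/x_0^{\deg S}$ on $\ell$.

We restrict $\varphi$ to a line of the other ruling. For general $b\in K$ and a variable $Y$, substitute
\[
u_0=v_0=1,\qquad u_1=t^{-w_2}Y,\qquad v_1=t^{w_2}b .
\]
Then $X_0$ becomes $1+\beta bY$, and $X_1,X_2,X_3$ become elements of the ideal $(t,Y)$ of $R[Y]$. So $\varphi$ becomes an element of $R[[Y]]$. It vanishes at the $2m$ points $Y=t^{w_2}c_j$ with $j\geq1$. Hence its value at $Y=t^{w_2}c_0$ is divisible by $t^{2mw_2}$.

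On the other hand, $S|_\ell$ is a polynomial in $v_1$ of degree at most $\sigma$ with nonzero reduction. For general $b$, its value at $t^{w_2}b$ has order at most $\sigma w_2$. It follows that $2mw_2\leq\kappa+\sigma w_3+\sigma w_2$. By Lemma \ref{first},
\[
(m+1)w_2\leq(3\sigma+1)w_3\leq4n_0(3\sigma+1)w_2 ,
\]
which is impossible for large $N$.
\end{proof}

\begin{proposition}\label{proper}
For $N\geq N_0$, the morphism $\Psi$ is proper.
\end{proposition}

\begin{proof}
We must extend $(\theta,\gamma,\phi)$ to an $R$-point of $Z$. By Lemma \ref{second} we have $\theta\in\PGL_4(R)$, so we may assume $\theta=1$. Limits and reductions now agree.

A line outside $W_0$ and a line of $W_0$ have different limits. They can meet over $F$ only on a hinge or on a line of $W_0$ belonging to a joint, and these lines are disjoint from $L_3$. By Remark \ref{conn}, no line outside $W_0$ has a limit meeting $L_3$.

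Suppose that $\gamma_v\notin G(R)$. Then a suitable matrix for $\gamma_v$ reduces to a matrix of rank one, with image $c\in\PP^1$. The kernel of the induced endomorphism of $K^2\oplus K^2$ defines a line in $\PP^3$. This line is disjoint from some red line $\ell\in W_v$, since the Pl\"ucker vectors of these lines span $\bigwedge^2K^4$. The limit of $\gamma_v\ell$ is the line through all the points $(a;c)$, which meets $L_3$. This is a contradiction. So $\gamma\in G^m(R)$, and the equations \eqref{E} hold over $R$.

Each body now has a limit projectively equivalent to it. By Proposition \ref{mechanism}(ii), distinct lines have distinct limits. On a line which is not a hinge, all the singular points of $W(\gamma)$ are fixed with respect to its body, so they have distinct limits.

Consider a line of a stop, passing through $(a;\gamma_vc)$. Since $L_a$ was reserved, the limit of this point is not the limit of a singular point on that line. By Remark \ref{conn}, it lies on the limit of no other line. Hence the inequalities \eqref{I} hold at $t=0$. In particular, the nodes on each hinge have distinct limits, too.

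By Remark \ref{conn} again, two lines whose limits meet must already meet over $F$. So $\gamma\in U(R)$, and we conclude by Lemma \ref{recognize}.
\end{proof}

\section{Connected components}

\begin{theorem}\label{main}
Let $X$ be a reduced quasi-projective scheme over $\overline\QQ$, and let $\Sigma$ be a nonempty finite set of closed points of $X$. There is $d_0$ such that the following holds for every $d\geq d_0$ and every $g$ below a bound depending on $d$.

There exist an open subset $U\subseteq X$ containing $\Sigma$ and an open and closed subscheme $\mathcal H\subseteq H_{d,g}$ such that
\[
\mathcal H_{\rm red}\cong\PGL_4\times Z',
\]
where $Z'$ is an open subset of a fiber product of projective bundles over $U$, and $Z'\to U$ is surjective.
\end{theorem}

\begin{proof}
We may replace $X$ by an affine open subset containing $\Sigma$. It is defined over a number field, so it is open and closed in the base change to $K$ of an affine $\QQ$-scheme. Hence we may assume that $X$ is as in section 3.

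Take $N\geq N_0$. By Lemma \ref{injective} and Proposition \ref{proper}, $\Psi$ is a closed immersion of the reduced scheme $Z$. By Proposition \ref{open}, its image is also open.

It remains to see which pairs $(d,g)$ occur. The degree tends to infinity with $N$, in steps of at most $2q$ by Proposition \ref{quadrics}(iii). Omitting some of the $2q$ spare lines, we obtain every large $d$. For fixed $d$, the $e_j$ only have to be large and distinct. So by \eqref{dg} we obtain every sufficiently negative $g$.
\end{proof}

Recall that the \emph{incidence graph} of a scheme has the irreducible components as vertices, two of them being joined when they meet. For the full Hilbert scheme of one-dimensional subschemes, this graph has radius at most $2$ by \cite{R}.

\begin{corollary}\label{cor}
Consider the connected components of the schemes $H_{d,g}$, with their reduced structure.
\begin{itemize}
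\item[(i)] Every irreducible variety over $\overline\QQ$ is stably birational to one of them, which is irreducible.
\item[(ii)] Every finite connected graph is the incidence graph of one of them.
\item[(iii)] Every singularity of a reduced scheme of finite type over $\overline\QQ$ occurs on one of them, up to a smooth factor.
\end{itemize}
\end{corollary}

\begin{proof}
The morphism $\mathcal H_{\rm red}\to U$ is surjective and, locally on $U$, it is the projection from an open subset of the product of $U$ with a smooth rational variety. So it induces bijections on the irreducible and on the connected components, and an isomorphism of incidence graphs. This gives (i) and (iii). For (ii), take for $X$ a nodal curve with the given dual graph. Let $\Sigma$ contain the nodes and a point of each component.
\end{proof}

\begin{corollary}\label{galois}
The group $\mathrm{Gal}(\overline\QQ/\QQ)$ acts faithfully on the set of connected components of $\coprod_{d,g}H_{d,g}$.
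\end{corollary}

\begin{proof}
Let $E$ be the compositum of all quadratic fields, and let $T$ be the kernel of the action. All the lines of the bodies are defined over $E$. Hence so are $Z\to X$ and $\Psi$, when $X$ is defined over $\QQ$.

Take for $X=\Sigma$ the set of roots of the minimal polynomial of an algebraic number. The fibers of $Z\to X$ are distinct connected components, and $\mathrm{Gal}(\overline\QQ/E)$ permutes them as it permutes the roots. Therefore $T$ meets $\mathrm{Gal}(\overline\QQ/E)$ trivially, and so it is an abelian group of exponent at most $2$. By the Artin--Schreier theorem, $T$ is trivial or is generated by a conjugate of complex conjugation. The second case is impossible, because $T$ is normal and $\overline\QQ\cap\mathbb R$ is not a normal extension of $\QQ$.
\end{proof}

\begin{example}
(i) If $X=\Sigma$ consists of $n$ points, then $H_{d,g}$ has at least $n$ connected components. At most one of them contains extremal curves, since these form an irreducible family \cite{MDP}.

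(ii) If $X$ is an elliptic curve, we obtain an irreducible connected component whose maximal rationally connected quotient is $X$. Two general curves in it cannot be joined by a chain of flat families of curves over rational bases. In particular, they cannot be joined by any sequence of changes of coordinates and Gr\"obner degenerations without embedded points.
\end{example}

\begin{remark}
Theorem \ref{main} extends by base change to every algebraically closed field of characteristic zero, for $X$ defined over $\overline\QQ$. It does not determine the nilpotent structure of $\mathcal H$, and it does not allow us to prescribe $U$ beyond the condition $\Sigma\subset U$. The curves constructed here are nonreduced, and no attempt has been made to keep their degree small.
\end{remark}

\end{document}
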